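\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defin}[thm]{Definition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ques}[thm]{Question}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\e}{\epsilon}
\newcommand{\w}{\omega}
\newcommand{\W}{\Omega}
\newcommand{\FIID}{\mathsf{FIID}}
\newcommand{\MEAS}{\mathsf{MEASURE}}
\DeclareMathOperator{\ham}{ham}

\title[Local constraints on the lattice]{Local constraints on the lattice:\\ factors of iid and universality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider labelings of $\Z^d$, or of a countable amenable group, by a finite alphabet subject to a local rule. We show that if the rule can be satisfied by a factor of iid, then it can be satisfied measurably on every free Borel action, with respect to every Borel probability measure. Thus the classes $\FIID$ and $\MEAS$ of locally checkable labeling problems coincide. On $\Z^d$ we also show that a shift of finite type that carries a Bernoulli measure contains a copy of every free ergodic system of smaller entropy. This characterizes the universal shifts of finite type. An example shows that a mixing measure is not enough.
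\end{abstract}
\maketitle

\tableofcontents

\section{Introduction}
\label{sec:intro}
Let $G$ be a countable group, let $A$ be a finite alphabet, and let $X \subset A^G$ be a shift of finite type: the set of configurations that obey a fixed local rule at every site. Proper colorings, perfect matchings and tilings of $\Z^d$ are examples. Suppose $G$ acts freely on a space $Y$ with a probability measure $\nu$. A measurable function $f \colon Y \to A$ writes a configuration along each orbit,
\[
    f^*(y) = (f(vy))_{v \in G},
\]
and we call $f$ a \emph{solution} if $f^*(y) \in X$ almost surely. The rule is in the class $\MEAS(G)$ if there is a solution for every such $(Y,\nu)$. It is in the class $\FIID(G)$ if there is a solution when $Y$ is a field of independent identically distributed (iid) uniform labels on $G$. By definition,
\begin{equation}
    \MEAS(G) \subset \FIID(G).
    \label{eq:inclusion}
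\end{equation}

Greb\'ik and Rozho\v{n} \cite{GR} compared these classes on $\Z^d$ with their Borel and finitary relatives, and left open whether they differ. Berlow, Bernshteyn, Lyons and Weilacher \cite{BBLW} then separated several of them for $d \geq 2$: measurable solutions need not give Borel ones, and factors of iid need not give finitary factors. As far as we know, the inclusion \eqref{eq:inclusion} has remained undecided for every $d \geq 2$. The problem is this:
\begin{quote}
    Is there a local rule on $\Z^d$ that can be satisfied with independent randomness at the sites, but cannot be satisfied measurably on some free action?
\end{quote}
The following general results bear on it.
\begin{enumerate}
    \item On a free measure-preserving action, a factor of iid can be imitated so that the rule fails only on a set of small measure \cite{AW}. This does not give a set of measure zero.
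    \item If $G$ is infinite and amenable, a free ergodic action factors onto every Bernoulli shift of smaller entropy \cite{OW}. This gives solutions when there is enough entropy. It says nothing about rotations of a torus, or about measures that are not invariant.
    \item On regular trees of degree at least three, independent randomness does help. There is a factor of iid perfect matching \cite{LN}, but Kun \cite{Kun} constructed regular acyclic graphings with no measurable perfect matching.
\end{enumerate}
We show that the answer on $\Z^d$ is no. In fact, \eqref{eq:inclusion} is an equality for every countable amenable group (Theorem~\ref{thm:measure}).

An older problem asks for solutions that are also one-to-one. A $\Z^d$ shift is \emph{universal} if every free ergodic system whose entropy is less than the topological entropy of the shift embeds in it. Krieger's generator theorem \cite{Kr} says that full shifts over $\Z$ are universal. Robinson and \c{S}ahin \cite{RS} proved universality for $\Z^d$ shifts of finite type with a uniform filling property and dense periodic points. Chandgotia and Meyerovitch \cite{CM} gave a much weaker sufficient condition, which covers proper colorings and planar domino tilings. These results start from a hypothesis on how patterns can be joined together. We need no such hypothesis: a shift of finite type that carries a Bernoulli measure of entropy $h$ contains every free ergodic system of entropy less than $h$ (Theorem~\ref{thm:embed}). This gives a necessary and sufficient condition for universality (Corollary~\ref{cor:threshold}). We embed one ergodic measure at a time, so we do not recover the results of \cite{CM} on Borel systems, or on systems that are not of finite type.

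Our starting point is the entropy argument of Chaika and Krishnan \cite{CK} for coalescing walks. They recode a configuration so that the inside of a box is a function of the trajectories through its boundary. If those trajectories have zero entropy, the data at the boundary have entropy of smaller order than the volume, and completely positive entropy makes the recoded factor trivial. In a shift of finite type, the data at the boundary \emph{always} have entropy of smaller order than the volume. We also recode the inside of each box as a function of its boundary, by choosing the legal filling closest to a target pattern. For a factor of iid, the same comparison of boundary with volume shows that the recoded configuration barely depends on the original one. It is therefore an exact solution that is almost equal to the target. Repeating this at larger and larger scales removes the randomness.

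\subsection{Acknowledgments}
Several other ideas are borrowed. That conditioning on little information hardly moves a Bernoulli process in Hamming distance is the extremality, or blowing-up, property from Ornstein theory; see \cite{Marton,MS}, and \cite{dHS} for a closely related statement about Markov random fields. Reusing random labels along a Borel coloring is a device from \cite{AW,CGMPT}. The tiles in Lemma~\ref{lem:tiles} come from Broder's min-wise hashing \cite{Broder}. The embedding argument uses Shannon's random coding. It keeps a surplus of entropy through successive approximations, as in the Burton--Rothstein proof of Krieger's theorem \cite{BKS}.

\section{Main results}
\label{sec:main results}
Let $e$ be the identity of $G$. The group acts on configurations by $(gx)(v) = x(vg)$. With this convention $f^*(gy) = g f^*(y)$. All spaces are standard Borel, and all actions and functions are Borel. A \emph{system} $(Y,\nu)$ is an action with an invariant probability measure. We discard invariant null sets when convenient.

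\begin{defin}[Local rules]
    A local rule consists of a finite alphabet $A$, a finite set $S \subset G$ containing $e$, and a set $\mathcal{R} \subset A^S$. We identify it with the shift of finite type
    \[
        X = \{ x \in A^G \colon (gx)|_S \in \mathcal{R} \text{ for all } g \in G \}.
    \]
\end{defin}

Let $\W = [0,1]^G$ with product Lebesgue measure $\Prob$. We also write $\Prob$ and $\E$ for probability and expectation on other spaces. A uniform label can be split into countably many independent uniform labels, so a function of several independent iid fields may be viewed as a function on $\W$.

\begin{defin}[The two classes]
    We say $X \in \FIID(G)$ if there is a $\psi \colon \W \to A$ with $\psi^*(\w) \in X$ almost surely. The law of $\psi^*$ is then a \emph{factor of iid measure} on $X$. We say $X \in \MEAS(G)$ if for every free action of $G$ on a space $Y$ and every probability measure $\nu$ on $Y$, there is an $f \colon Y \to A$ with $f^*(y) \in X$ for $\nu$-almost every $y$.
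\end{defin}
The measure $\nu$ in this definition need not be invariant.

\begin{thm}
    For every countable amenable group $G$, and in particular for $G = \Z^d$,
    \[
        \FIID(G) = \MEAS(G).
    \]
    \label{thm:measure}
\end{thm}

Now let $G = \Z^d$, $d \geq 1$, and let $H$ denote Shannon entropy. The entropy rate of a finite-valued function $f$ on a system $(Y,\nu)$ is
\[
    h(f) = \lim_{m \to \infty} m^{-d} H\big(f^*|_{[0,m)^d}\big) = \inf_m m^{-d} H\big(f^*|_{[0,m)^d}\big),
\]
and $h(Y) = \sup_f h(f)$. For an invariant measure $\mu$ on $X$, we write $h(\mu)$ for the entropy of $(X,\mu)$. We say that $(Y,\nu)$ \emph{embeds} in $X$ if there is a solution $f$ such that $f^*$ is one-to-one on a set of full measure. Equivalently, $(Y,\nu)$ is isomorphic to an invariant measure on $X$. The factor of iid measures on $X$ are exactly the Bernoulli measures, that is, those isomorphic to an iid field \cite{OW}.

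\begin{thm}
    Let $X \subset A^{\Z^d}$ be a shift of finite type, and let $\mu$ be a factor of iid measure on $X$. Then every free ergodic $\Z^d$ system $(Y,\nu)$ with $h(Y) < h(\mu)$ embeds in $X$.
    \label{thm:embed}
\end{thm}

\begin{cor}
    For every shift of finite type $X \subset A^{\Z^d}$, the largest $t \geq 0$ such that all free ergodic systems of entropy less than $t$ embed in $X$ is
    \[
        \sup \{ h(\mu) \colon \mu \text{ is a factor of iid measure on } X \},
    \]
    where $\sup \emptyset = 0$. Hence $X$ is universal if and only if this supremum is its topological entropy. In particular, $X$ is universal if it has a Bernoulli measure of maximal entropy.
    \label{cor:threshold}
\end{cor}

The next example shows that the iid hypothesis cannot be weakened to mixing in Theorem~\ref{thm:measure}.
\begin{prop}
    There is a shift of finite type on $\Z^2$ that carries a mixing invariant measure and is not in $\MEAS(\Z^2)$.
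    \label{prop:example}
\end{prop}

\begin{ques}
    If a $\Z^d$ shift of finite type carries a measure of completely positive entropy, must it be in $\MEAS(\Z^d)$?
\end{ques}

\section{Proofs}

\subsection{Recoding from the boundary}
\label{sec:recoding}
In this section $G$ is amenable and $(Y,\nu)$ is any system. For Theorem~\ref{thm:measure}, $Y$ will be a single point. The group acts diagonally on $(Y \times \W, \nu \times \Prob)$, and a solution $\psi \colon Y \times \W \to A$ is called a \emph{randomized solution over $Y$}. Given such a $\psi$, we take independent $y \sim \nu$ and $\w,\w' \sim \Prob$, and write
\begin{equation}
    x = \psi^*(y,\w), \qquad x' = \psi^*(y,\w').
    \label{eq:two samples}
\end{equation}

We call $\phi \colon Y \times \W \to A$ \emph{simple} if it depends only on a finite-valued function of $y$ and on finitely many binary digits of finitely many labels. These data generate the $\sigma$-algebra. So every $\psi \colon Y \times \W \to A$ agrees with a simple function outside a set of arbitrarily small measure.

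For finite $T \subset G$, let
\[
    \partial T = \{ v \in T \colon S S^{-1} v \not\subset T \},
\]
and let $\ham_T(z,t)$ be the number of sites of $T$ at which $z$ and $t$ differ. For $x \in X$ and a target $t \in A^G$, define
\begin{equation}
    D_T(x,t) = \min \{ \ham_T(z,t) \colon z \in X,\ z|_{\partial T} = x|_{\partial T} \}.
    \label{eq:repair cost}
\end{equation}
Our first lemma says that one sample can be fitted to the boundary of another by changing few symbols. It rests on the following inequality.

\begin{thm}[Marton \cite{Marton}]
    Let $\pi$ be a product probability measure on a product of $N$ finite sets, and let $\pi'$ be a probability measure with relative entropy $K$ with respect to $\pi$. There is a coupling of $\pi'$ and $\pi$ in which the expected number of unequal coordinates is at most $\sqrt{NK/2}$.
    \label{thm:marton}
\end{thm}

\begin{lem}[Gluing lemma]
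    Let $\psi$ be a randomized solution over $Y$ and let $\eta > 0$. There is an $M < \infty$ such that for all finite $T \subset G$,
    \[
        \E D_T(x,x') \leq \eta |T| + M \sqrt{|T|\,|\partial T|}.
    \]
    \label{lem:gluing}
\end{lem}
\begin{proof}
    Choose a simple $\phi$ with $\Prob(\phi \neq \psi) \leq \eta/2$. Say it reads the first $k$ digits of the labels in the finite set $W$. Then $\phi^*(y,\w)(v)$ reads only the labels in $Wv$, so each label affects at most $|W|$ symbols of $\phi^*$. Let $Z(\w)$ list the first $k$ digits of the label at each site of $WT$. This is a vector with at most $|W||T|$ independent coordinates.

    Fix $y$ such that $\psi^*(y,\cdot) \in X$ almost surely. Let $b(\w) = \psi^*(y,\w)|_{\partial T}$, and let $p_b$ be the probability of the value $b$. The boundary carries little entropy:
    \begin{equation}
        \sum_b p_b \log (1/p_b) \leq |\partial T| \log |A|.
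        \label{eq:boundary entropy}
    \end{equation}
    The law of $Z$ given $b(\w) = b$ has density at most $1/p_b$ with respect to the law of $Z$. So its relative entropy is at most $\log(1/p_b)$. Couple these two laws by Theorem~\ref{thm:marton}. Extend this to a coupling of $\Prob(\,\cdot \mid b(\w) = b)$ with $\Prob$, by sampling each field conditionally on its value of $Z$. Then average the couplings over $b$ with weights $p_b$.

    We obtain two fields $\tilde\w$ and $\tilde\w'$, each with law $\Prob$, such that $\tilde\w'$ is independent of $b(\tilde\w)$. By Jensen's inequality and \eqref{eq:boundary entropy}, the expected number of coordinates at which $Z(\tilde\w)$ and $Z(\tilde\w')$ differ is at most
    \[
        \Delta = \sqrt{ \tfrac12 |W|\,|T|\,|\partial T| \log |A| }.
    \]
    For our fixed $y$, the variable $D_T(x,x')$ is a function of $(b(\w),\w')$. This pair has the same law as $(b(\tilde\w),\tilde\w')$, for which $z = \psi^*(y,\tilde\w)$ is a competitor in \eqref{eq:repair cost}. Therefore,
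    \begin{align*}
        \E[ D_T(x,x') \mid y ]
        & \leq \E \big[ \ham_T\big( \psi^*(y,\tilde\w), \psi^*(y,\tilde\w') \big) \mid y \big] \\
        & \leq 2\, \E \big[ \ham_T\big( \psi^*(y,\w), \phi^*(y,\w) \big) \mid y \big] + |W| \Delta.
    \end{align*}
    Integrate the two ends of this inequality over $y$. By invariance, the first term on the right becomes $2|T|\,\Prob(\phi \neq \psi) \leq \eta |T|$.
\end{proof}

Next we cut the group into finite tiles, using an iid field $\sigma \in \W$. We always assume that the labels of $\sigma$ are distinct, which holds almost surely.

\begin{lem}
    Let $L \subset G$ be finite and let $\eta > 0$. There is a partition of $G$, depending equivariantly on $\sigma$, whose tile $T$ at $e$ has the following properties. It lies in a fixed finite set, it is determined by the labels in a fixed finite set, and $\Prob(L \not\subset T) < \eta$.
    \label{lem:tiles}
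\end{lem}
\begin{proof}
    By amenability, there is a finite $F$ with $\sum_{v \in L} |F \triangle Fv| < \eta |F|$. Let $p(v)$ be the site of $Fv$ with the smallest label, and let the tiles be the level sets of $p$. Then $T \subset F^{-1}F$, and $T$ is determined by the labels in $FF^{-1}F$. If the smallest label in $F \cup Fv$ lies in $F \cap Fv$, then $p(v) = p(e)$. So $\Prob(v \notin T) \leq |F \triangle Fv|/|F|$.
\end{proof}

Let $R \subset G$ be a random set whose joint law with $\sigma$ is invariant. Shifting the $v$th term below by $v$ gives the mass transport identity
\begin{equation}
    \E \frac{|R \cap T|}{|T|}
    = \sum_{v \in G} \E \frac{1\{v \in R,\ v \in T\}}{|T|}
    = \sum_{v \in G} \E \frac{1\{e \in R,\ v^{-1} \in T\}}{|T|}
    = \Prob(e \in R).
    \label{eq:mass transport}
\end{equation}

An equivariant map with values in $A^G$ is \emph{local with window $V$} if $V$ is a finite set containing $e$, and the output at $e$ depends only on the restrictions of the inputs to $V$. The output on a set $U$ then depends only on the inputs on $VU$.

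\begin{lem}[Recoding lemma]
    Let $\psi$ be a randomized solution over $Y$ and let $\eta > 0$. There is a local map $\Phi \colon \W \times X \times A^G \to X$ such that
    \[
        \Prob\big( \Phi(\sigma,x,x')(e) \neq x'(e) \big) < \eta,
    \]
    where $x,x'$ are as in \eqref{eq:two samples} and $\sigma$ is an independent iid field.
    \label{lem:recoding}
\end{lem}
\begin{proof}
    Take tiles from Lemma~\ref{lem:tiles}. Given $x \in X$ and $t \in A^G$, let $\Phi(\sigma,x,t)$ agree on each tile $T$ with a minimizer $z_T$ in \eqref{eq:repair cost}. If there are several minimizing patterns on $T$, take the lexicographically first, using a fixed order on $A$ and ordering the sites by $\sigma$. The pattern chosen depends only on $T$, $\sigma|_T$, $x|_{\partial T}$ and $t|_T$. So $\Phi$ is equivariant and local.

    To see that the output is in $X$, consider the rule at $g$, which involves the sites $Sg$. Suppose $Sg$ contains a site $v \in T \setminus \partial T$ for some tile $T$. Then $Sg \subset SS^{-1}v \subset T$, and the output agrees with $z_T \in X$ on $Sg$. Otherwise, every site of $Sg$ is on the boundary of its tile, and the output agrees with $x \in X$ on $Sg$.

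    Now let $T$ be the tile at $e$, which is independent of $(x,x')$. Let $M$ be given by Lemma~\ref{lem:gluing} for $\eta/2$. Apply \eqref{eq:mass transport} first to the set where the output differs from $x'$, and then to the union of the tile boundaries. With Jensen's inequality, this gives
    \begin{align*}
        \Prob\big( \Phi(\sigma,x,x')(e) \neq x'(e) \big)
        = \E \frac{D_T(x,x')}{|T|}
        & \leq \frac{\eta}{2} + M \left( \E \frac{|\partial T|}{|T|} \right)^{1/2} \\
        & = \frac{\eta}{2} + M\, \Prob( SS^{-1} \not\subset T )^{1/2}.
    \end{align*}
    Since $M$ does not depend on the tiles, we can choose them so that the last term is less than $\eta/2$.
\end{proof}

\subsection{Measurable solutions}
\label{sec:measurable}
A free action need not carry an iid field. However, it carries random fields that are iid inside any prescribed finite window. We use infinitely many such fields, with growing windows. The next proposition shows that this is all a solution needs.

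\begin{prop}
    Let $G$ be amenable and let $X \in \FIID(G)$. Let $\ell_1,\ell_2,\ldots$ be independent iid uniform fields on $G$. There are finite sets $U_1,U_2,\ldots \subset G$ and a function $\zeta \colon \prod_j [0,1]^{U_j} \to A$ such that the configuration
    \[
        z(v) = \zeta\big( (v\ell_1)|_{U_1}, (v\ell_2)|_{U_2}, \ldots \big)
    \]
    is in $X$ almost surely.
    \label{prop:layers}
\end{prop}
\begin{proof}
    Let $\psi \colon \W \to A$ be a solution. Split $\ell_j$ into two independent iid fields $\w_j$ and $\sigma_j$, and put $x_j = \psi^*(\w_j)$. Let $U_0 = \{e\}$.

    Suppose $U_{j-1}$ has been chosen, and let $\eta_j = 2^{-j-1}/|U_{j-1}|$. Apply Lemma~\ref{lem:recoding} with $Y$ a point and $\eta = \eta_j$ to get a map $\Phi_j$. Choose a simple $\phi_j$ so close to $\psi$ that $\phi_j^*$ and $\psi^*$ agree on the window of $\Phi_j$ with probability at least $1-\eta_j$. For $x \in X$, define
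    \[
        \Theta_j(x) = \Phi_j\big( \sigma_j, x, \phi_j^*(\w_j) \big) \in X.
    \]
    This is a local function of $(\ell_j,x)$, with some window $V_j$. Put $U_j = V_j U_{j-1}$. The maps $\Theta_j$ have two properties:
    \begin{enumerate}
        \item $\Theta_j(x)|_{U_{j-1}}$ is determined by $\ell_j|_{U_j}$ and $x|_{U_j}$.
        \item $\Theta_j(x_{j+1})$ agrees with $x_j$ on $U_{j-1}$ with probability at least $1 - 2^{-j}$.
    \end{enumerate}
    The second holds because $x_{j+1}$, $x_j$ and $\sigma_j$ are independent, so the probability of a disagreement at any one site is at most $2\eta_j$.

    Let $z_0 = x_1$ and
    \[
        z_k = \Theta_1 \circ \Theta_2 \circ \cdots \circ \Theta_k (x_{k+1}) \in X.
    \]
    The configurations $z_k$ and $z_{k-1}$ are the images of $\Theta_k(x_{k+1})$ and $x_k$ under $\Theta_1 \circ \cdots \circ \Theta_{k-1}$. By the two properties, $\Prob(z_k(e) \neq z_{k-1}(e)) \leq 2^{-k}$. By the Borel--Cantelli lemma and invariance, $z_k$ converges at every site almost surely. The limit $z$ is an equivariant function of the fields, and $z \in X$ because $X$ is closed.

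    By the first property, $z_k(e)$ is a function of $\ell_1|_{U_1},\ldots,\ell_k|_{U_k}$ and $\ell_{k+1}$. Condition on all of the restrictions $\ell_j|_{U_j}$, $j \geq 1$. Then $z(e) = \lim_k z_k(e)$ is a tail function of the independent sequence $(\ell_j|_{G \setminus U_j})_{j \geq 1}$. By Kolmogorov's zero-one law it is almost surely constant. So $z(e)$ is almost surely equal to a function $\zeta$ of the restrictions. Equivariance gives the formula at the other sites.
\end{proof}

We need one fact from descriptive set theory.
\begin{thm}[Kechris--Solecki--Todorcevic \cite{KST}]
    A Borel graph whose degrees are at most $k < \infty$ has a Borel proper coloring with $k+1$ colors.
    \label{thm:kst}
\end{thm}
Thus, for a free action on $Y$ and a finite $L \subset G$, there is a function $\chi$ on $Y$ with at most $2|L|+1$ values such that $\chi(vy) \neq \chi(y)$ for all $y$ and all $v \in L \setminus \{e\}$.

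\begin{proof}[Proof of Theorem~\ref{thm:measure}]
    The action on $\W$ is free on the set where the labels are distinct, so \eqref{eq:inclusion} holds. Conversely, let $X \in \FIID(G)$ and take $U_j$, $\zeta$ and $z$ from Proposition~\ref{prop:layers}. Let $G$ act freely on $Y$, and let $\nu$ be any probability measure on $Y$.

    For each $j$, choose $\chi_j \colon Y \to \mathbb{N}$ so that for every $y$, the colors $\chi_j(vy)$, $v \in U_j S$, are distinct. Let $\xi = (\xi_{j,i})_{j,i}$ be an array of iid uniform variables. Define
    \[
        \ell_j^y(v) = \xi_{j,\chi_j(vy)}, \qquad
        f_\xi(y) = \zeta\big( \ell_1^y|_{U_1}, \ell_2^y|_{U_2}, \ldots \big).
    \]
    The map $(\xi,y) \mapsto f_\xi(y)$ is Borel, and $\ell_j^{gy} = g \ell_j^y$.

    Fix $y$. The pattern $f_\xi^*(y)|_S$ reads the variables $\ell_j^y(v)$ with $j \geq 1$ and $v \in U_j S$. These are distinct entries of $\xi$, so they are iid uniform. Hence $f_\xi^*(y)|_S$ has the same law as $z|_S$, and it lies in $\mathcal{R}$ almost surely. Applying this at the countably many points of the orbit of $y$, we get
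    \[
        \Prob\big( f_\xi^*(y) \in X \big) = 1 \quad \text{for every } y \in Y.
    \]
    By Fubini's theorem, there is a $\xi$ such that $f_\xi^*(y) \in X$ for $\nu$-almost every $y$.
\end{proof}

\subsection{Embeddings}
\label{sec:embeddings}
In this section $G = \Z^d$, written additively, and $(Y,\nu)$ is a free ergodic system. The system $Y \times \W$ is ergodic because $\W$ is mixing. A \emph{joining} is an invariant probability measure $\lambda$ on pairs $(y,y') \in Y \times Y$ with both marginals equal to $\nu$. Given $f \colon Y \to A$, let $\lambda_f$ be the joining in which $f^*(y) = f^*(y')$, and $y$ and $y'$ are conditionally independent given this common value. If $y = y'$ almost surely under $\lambda_f$, then the conditional laws are point masses, and so $f^*$ is one-to-one on a set of full measure.

The plan is to build randomized solutions that are closer and closer to functions of $y$, and that reveal more and more about $y$. Each of them keeps an entropy rate strictly above $h(Y)$. This surplus pays for an error-correcting code at the next step.

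We use two standard theorems; see \cite{KW,OW}.
\begin{thm}[Rokhlin lemma]
    For a free $\Z^d$ system, a cube $F$ and $\eta > 0$, there is a set $B$ whose translates $gB$, $g \in F$, are disjoint and have total measure at least $1-\eta$.
    \label{thm:rokhlin}
\end{thm}
\begin{thm}[Shannon--McMillan]
    Consider a finite-valued ergodic process on $\Z^d$ with entropy rate $h$, and let $\gamma > 0$. Call a pattern on a cube $Q$ typical if its probability is between $e^{-(h+\gamma)|Q|}$ and $e^{-(h-\gamma)|Q|}$. The probability that the pattern on $Q$ is typical tends to $1$ as $|Q| \to \infty$.
    \label{thm:sm}
\end{thm}

For $0 < \delta \leq 1/2$, put
\[
    \beta_k(\delta) = -\delta \log \delta - (1-\delta)\log(1-\delta) + \delta \log k.
\]
Suppose two random variables with values in a set of size $k$ differ with probability at most $\delta$. Fano's inequality says that the conditional entropy of one given the other is at most $\beta_k(\delta)$. If they are functions on a system, their entropy rates therefore differ by at most $\beta_k(\delta)$. We also use the counting bound
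\begin{equation}
    \sum_{i \leq \delta N} \binom{N}{i} k^i \leq e^{N \beta_k(\delta)}.
    \label{eq:hamming ball}
\end{equation}

From now on, let $Q = [0,m)^d$ and $\Lambda = [-5m,5m)^d$.

\begin{lem}
    Let $x$ be a finite-valued ergodic process with entropy rate $h$, and let $r < h$. Let $\mathcal{L}$ assign to each pattern on $\Lambda \setminus Q$ a list of at most $e^{r|Q|}$ patterns on $Q$. Then
    \[
        \Prob\big( x|_Q \in \mathcal{L}(x|_{\Lambda \setminus Q}) \big) \to 0
    \]
    as $m \to \infty$, uniformly in $\mathcal{L}$.
    \label{lem:lists}
\end{lem}
\begin{proof}
    The set $\Lambda \setminus Q$ is a union of $10^d - 1$ translates of $Q$. By Theorem~\ref{thm:sm}, with probability tending to $1$, $x$ is typical on each of these translates and on $\Lambda$. At most $\exp\big( ((10^d-1)(h+\gamma) + r)|Q| \big)$ such patterns on $\Lambda$ belong to the event in the statement. Each has probability at most $\exp( -10^d (h-\gamma)|Q| )$. The product tends to $0$ if $2 \cdot 10^d \gamma < h - r$.
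\end{proof}

The next proposition does not involve $X$. Its main point is that $C$ is chosen before the accuracy $\delta$.

\begin{prop}
    Let $\psi \colon Y \times \W \to A$ satisfy $h(\psi) > h(Y)$. There is a constant $C = C(\psi)$ with the following property. Let $\alpha$ be a finite-valued function on $Y$, let $V \subset \Z^d$ be finite, let $\tau \colon Y \times A^V \to [0,\infty)$ be bounded, and let $\delta > 0$. Then there is an $f \colon Y \to A$ such that
    \begin{equation}
        \int \tau\big(y,f^*(y)|_V\big) \, d\nu \leq \E\, \tau\big(y,\psi^*(y,\w)|_V\big) + \delta,
        \label{eq:test}
    \end{equation}
    and such that for every joining $\lambda$,
    \begin{equation}
        \lambda\big( \alpha(y) \neq \alpha(y') \big) \leq C \lambda\big( f(y) \neq f(y') \big) + \delta.
        \label{eq:separation}
    \end{equation}
    \label{prop:code}
\end{prop}
\begin{proof}
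    Choose $s > 0$ with $h(\psi) > h(Y) + 4s$. Then choose $\rho \in (0,1/2)$ and $\kappa \in (0,1)$ with
    \[
        \beta_{|A|}(\rho) \leq s, \qquad (1+\kappa)^d (h(Y) + s) \leq h(Y) + 2s.
    \]
    We will show that $C = 2^d/\rho$ works.

    Given $\alpha,V,\tau$ and $\delta$, choose a simple $\phi$ so close to $\psi$ that
    \begin{equation}
        h(\phi) > h(Y) + 4s, \qquad \E\,\tau(y,\phi^*|_V) \leq \E\,\tau(y,\psi^*|_V) + \delta/2.
        \label{eq:simple approximation}
    \end{equation}
    Refining $\alpha$ only strengthens \eqref{eq:separation}. So we may assume that $\phi$ depends only on $\alpha(y)$ and $\w|_W$, where $W = [-w,w]^d$. Let $m \geq w$ be large enough that $V \subset \Lambda$. Below, $o(1)$ refers to $m \to \infty$ with all of these choices fixed. Put
    \[
        n = \lfloor (1+\kappa)m \rfloor, \qquad F = [0,n)^d, \qquad J = \{ g \in \Z^d \colon g + Q + W \subset F \}.
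    \]
    Then $J \subset F$, $|F| \leq 2^d|Q|$, and $|F|/|J|$ stays bounded as $m \to \infty$.

    \emph{The code.} Since $h(\alpha) \leq h(Y)$, Theorem~\ref{thm:sm} gives a set $\mathcal{T}$ of at most $e^{(h(Y)+s)|F|}$ patterns such that $N = \{ y \colon \alpha^*(y)|_F \notin \mathcal{T} \}$ has measure $o(1)$. Let $B_0$ be given by Theorem~\ref{thm:rokhlin} for $F$ and $\eta = 1/m$. For some $g_0 \in F$ we have $\nu(g_0 B_0 \cap N) \leq \nu(N)/|F|$. Put $B = g_0 B_0 \setminus N$. The sets $gB$, $g \in F$, are disjoint, and their union, the \emph{tower}, has measure $1 - o(1)$.

    By Theorem~\ref{thm:kst}, there is a function $\chi$ on $Y$ with $O(m^d)$ values such that $\chi(vy) \neq \chi(y)$ whenever $0 < |v|_\infty \leq 12m$. The \emph{name} of $y \in B$ is $a(y) = (\alpha^*(y)|_F, \chi(y))$. The set $\mathcal{N}$ of names satisfies
    \begin{equation}
        |\mathcal{N}| \leq O(m^d)\, e^{(h(Y)+2s)|Q|}.
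        \label{eq:number of names}
    \end{equation}
    Give each point an \emph{address}: let $c(gy) = (a(y),g)$ for $y \in B$ and $g \in F$, and let $c = \chi$ off the tower. The two kinds of address are regarded as distinct. If $c(vy) = c(y)$ and $v \neq 0$, then $|v|_\infty > 12m$. Indeed, for points of the tower, the two base points also differ by $v$ and have the same color.

    Let $\xi$ be an array of iid uniform variables indexed by the addresses, and define
    \[
        \w^y(v) = \xi_{c(vy)}, \qquad f(y) = \phi(y,\w^y).
    \]
    For each $y$, the addresses $c(vy)$, $v \in \Lambda + W$, are distinct. So if $y \sim \nu$ is independent of $\xi$, then
    \begin{equation}
        \big(y, f^*(y)|_\Lambda\big) \text{ has the same law as } \big(y, \phi^*(y,\w)|_\Lambda\big).
        \label{eq:same law}
    \end{equation}
    If $y \in B$ has name $a$ and $g \in J$, then the pattern $f^*(gy)|_Q$ is determined by $a$, $g$ and the entries of $\xi$ with addresses $(a,\cdot)$. Call this pattern the \emph{codeword} $t_{a,g}$.

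    \emph{Few points are ambiguous.} Let $E$ be the set of $y \in Y$ for which there is a pair $(a,g) \in \mathcal{N} \times J$ with
    \[
        c(y) \neq (a,g) \quad \text{and} \quad \ham_Q\big( f^*(y), t_{a,g} \big) \leq \rho |Q|.
    \]
    This set depends on $\xi$. We claim that $\E\,\nu(E) = o(1)$. Take $y \sim \nu$ independent of $\xi$, and consider two cases for the name $a$.

    Suppose first that no address $(a,\cdot)$ occurs among the $c(py)$, $p \in Q + W$. Form an array $\tilde\xi$ from $\xi$ by replacing the entries at these addresses $c(py)$ with fresh uniform variables. This does not change $t_{a,g}$. Given $y$ and the replaced entries, $\tilde\xi$ is an iid uniform array. Hence it is independent of $f^*(y)|_Q$. In the present case, $f^*(y)|_Q$ is within distance $\rho|Q|$ of a codeword made from $\tilde\xi$. By \eqref{eq:hamming ball} and \eqref{eq:number of names}, the number of patterns with this property is at most
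    \[
        |\mathcal{N}|\,|J|\, e^{s|Q|} \leq e^{(h(Y)+4s)|Q|}
    \]
    for large $m$. Condition on $\tilde\xi$ and apply Lemma~\ref{lem:lists} to $\phi^*$, with a constant list. By \eqref{eq:simple approximation} and \eqref{eq:same law}, this case has probability $o(1)$.

    Suppose next that $c(py) = (a,g')$ for some $p \in Q + W$ and $g' \in F$. Put $v = p - g' + g$. Then $c(vy) = (a,g)$, so $v \neq 0$ and $t_{a,g} = f^*(vy)|_Q$. The coordinates of $v$ lie in $(-3m,4m)$, so $Q + v \subset \Lambda$. Writing $x = f^*(y)$, we have
    \[
        x(q) = x(q+v) \quad \text{for all but at most } \rho|Q| \text{ sites } q \in Q.
    \]
    Now $x|_Q$ is determined by $x|_{\Lambda \setminus Q}$, the vector $v$, the exceptional sites and the symbols at those sites. To find $x(q)$, follow $q, q+v, q+2v, \ldots$ to the first site that is exceptional or lies outside $Q$. By \eqref{eq:hamming ball}, $x|_Q$ belongs to a list of at most $|\Lambda| e^{s|Q|}$ patterns that depends only on $x|_{\Lambda \setminus Q}$. By Lemma~\ref{lem:lists} and \eqref{eq:same law}, this case also has probability $o(1)$. This proves the claim.

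    By Markov's inequality, there is a set of arrays $\xi$ of probability $1 - o(1)$ on which $\nu(E) = o(1)$ uniformly. By \eqref{eq:simple approximation} and \eqref{eq:same law}, the mean of the left side of \eqref{eq:test} is at most $\E\,\tau(y,\psi^*|_V) + \delta/2$. Since $\tau \geq 0$, conditioning on that set of arrays multiplies the mean by at most $1 + o(1)$. So for large $m$ we may fix a $\xi$ for which \eqref{eq:test} holds and $\nu(E) = o(1)$.

    \emph{Decoding.} Let $\lambda$ be a joining. Consider the pairs $(y,y')$ with $y \in B$, and call such a pair \emph{matched} if $y' \in B$ and $a(y') = a(y)$. For a matched pair, $\alpha(gy) = \alpha(gy')$ for all $g \in F$. Divide the unmatched pairs into the set $P_1$ on which $\ham_F(f^*(y),f^*(y')) \leq \rho|Q|$, and the remaining set $P_2$.

    Let $(y,y') \in P_1$ and $g \in J$. Then $f^*(gy')|_Q$ is within distance $\rho|Q|$ of $t_{a(y),g}$. Also $c(gy') \neq (a(y),g)$, because the pair is unmatched. So $gy' \in E$. The sets $gP_1$, $g \in J$, are disjoint because the levels of the tower are. Therefore,
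    \[
        |J|\,\lambda(P_1) \leq \nu(E).
    \]
    By Markov's inequality and the disjointness of the levels,
    \[
        \rho|Q|\,\lambda(P_2) \leq \sum_{g \in F} \lambda\big( y \in B,\ f(gy) \neq f(gy') \big) \leq \lambda\big( f(y) \neq f(y') \big).
    \]
    If $\alpha(y) \neq \alpha(y')$, then either $y$ is off the tower or $(y,y') \in g(P_1 \cup P_2)$ for some $g \in F$. Hence
    \[
        \lambda\big( \alpha(y) \neq \alpha(y') \big) \leq o(1) + \frac{|F|}{|J|}\,\nu(E) + \frac{2^d}{\rho}\,\lambda\big( f(y) \neq f(y') \big).
    \]
    The first two terms do not depend on $\lambda$, and their sum is less than $\delta$ for large $m$.
\end{proof}

The function $f$ need not be a solution. We now repair it with the recoding lemma, after mixing in enough randomness to keep a surplus of entropy.

\begin{prop}
    Let $\psi$ be a randomized solution over $Y$ with $h(\psi) > h(Y)$, and let $f_0 \colon Y \to A$ satisfy $\Prob(\psi \neq f_0) < \delta_0$. Let $\alpha$ be a finite-valued function on $Y$, and let $\delta \in (0,1)$. Then there are a randomized solution $\psi'$ over $Y$ and a function $f \colon Y \to A$ such that
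    \[
        h(\psi') > h(Y), \qquad \Prob(\psi' \neq f) < \delta, \qquad \nu(f \neq f_0) \leq 3\delta_0,
    \]
    and \eqref{eq:separation} holds for every joining, with $C = C(\psi)$.
    \label{prop:step}
\end{prop}
\begin{proof}
    Put $\eta = \delta/2$ and $\gamma = \eta\,(h(\psi) - h(Y))/4$. Refine $\alpha$ so that $h(\alpha) > h(Y) - \gamma$, and let $k$ be the number of its values. Choose $\e \in (0,\delta/10)$ so that $\beta_k(\e) < \gamma$ and $\beta_{|A|}(5\e) < \gamma$.

    Let $\Phi$ be given by Lemma~\ref{lem:recoding} with error $\e$, and let $V$ be its window. For fixed $y \in Y$ and $t \in A^V$, define
    \[
        r(y,t) = \Prob\big( \Phi(\sigma,\psi^*(y,\w),t)(0) \neq t(0) \big),
    \]
    where the probability is over the independent fields $\sigma$ and $\w$. With $x'$ as in \eqref{eq:two samples}, we have $\E\, r(y,x'|_V) < \e$. So the function
    \[
        \tau(y,t) = \frac{r(y,t)}{\e} + \frac{1\{t(0) \neq f_0(y)\}}{\delta_0}
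    \]
    satisfies $\E\,\tau(y,x'|_V) < 2$. Apply Proposition~\ref{prop:code} with this $\tau$, and with $\e$ in place of $\delta$. We get an $f$ that satisfies \eqref{eq:separation} with error $\e$, and
    \begin{equation}
        \int r\big(y,f^*(y)|_V\big)\,d\nu \leq 3\e, \qquad \nu(f \neq f_0) \leq 3\delta_0.
        \label{eq:f is repairable}
    \end{equation}
    Under $\lambda_f$, \eqref{eq:separation} says that $\alpha(y) \neq \alpha(y')$ with probability at most $\e$. These two variables are conditionally independent given $f^*(y)$. Hence $H(\alpha \mid f^*) \leq H(\alpha(y) \mid \alpha(y')) \leq \beta_k(\e)$, and
    \begin{equation}
        h(f) \geq h(\alpha) - H(\alpha \mid f^*) > h(Y) - 2\gamma.
        \label{eq:entropy of f}
    \end{equation}

    Next we build the target. Take tiles from Lemma~\ref{lem:tiles}, and let each tile toss a coin with success probability $\eta$, using a fresh label at one of its sites, say the lexicographically first. This gives a factor of iid field $\theta \in \{0,1\}^{\Z^d}$ with $\Prob(\theta(0) = 1) = \eta$. We can make it constant on any given finite set with probability as close to $1$ as we like. Take $\theta$ independent of $y,\w,\w'$ and $\sigma$, and put
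    \[
        t(v) =
        \begin{cases}
            x'(v) & \text{if } \theta(v) = 1,\\
            f(vy) & \text{if } \theta(v) = 0.
        \end{cases}
    \]

    To estimate the entropy rate $h(t)$ of this process, let $z = (x',f^*(y))$. Then $z$ is independent of $\theta$, and given $\theta$, the pattern $t|_Q$ is a function of $z|_Q$. If a cube $R$ is tiled by translates of $Q$, then
    \[
        H(z|_R) = H(z|_R \mid \theta) \leq H(t|_R) + \frac{|R|}{|Q|}\big( H(z|_Q) - H(t|_Q \mid \theta) \big).
    \]
    Divide by $|R|$ and let $R$ grow. In $H(t|_Q \mid \theta)$, keep only the two events on which $\theta$ is constant on $Q$. This gives
    \[
        h(t) \geq h(z) - \frac{H(z|_Q)}{|Q|} + \Prob(\theta|_Q \equiv 1)\, h(\psi) + \Prob(\theta|_Q \equiv 0)\, h(f).
    \]
    Choose first a large cube $Q$ and then the field $\theta$, so that $\theta$ is constant on $V$ with probability at least $1 - \e$, and so that
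    \begin{equation}
        h(t) > \eta\, h(\psi) + (1-\eta)\, h(f) - \gamma > h(Y) + \gamma.
        \label{eq:entropy of target}
    \end{equation}
    The last inequality uses \eqref{eq:entropy of f} and $\eta\, h(\psi) = \eta\, h(Y) + 4\gamma$.

    Finally, let $\psi' = \Phi(\sigma,\psi^*(y,\w),t)(0)$. This is a function of $y$ and finitely many independent iid fields. It is a randomized solution because $\Phi$ is equivariant and takes values in $X$. Since $(\sigma,\w)$ is independent of $(y,t)$,
    \[
        \Prob(\psi' \neq t(0)) = \E\, r(y,t|_V) \leq \e + 3\e + \e.
    \]
    The three terms bound the contributions from $\theta|_V \equiv 1$, from $\theta|_V \equiv 0$ (by \eqref{eq:f is repairable}), and from the remaining event. By \eqref{eq:entropy of target} and Fano's inequality, $h(\psi') \geq h(t) - \beta_{|A|}(5\e) > h(Y)$. Also $\Prob(\psi' \neq f) \leq 5\e + \eta < \delta$.
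\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:embed}]
    Let $\psi_0 \colon \W \to A$ be a solution for which $\psi_0^*$ has law $\mu$. Viewed as a randomized solution over $Y$, it satisfies $h(\psi_0) > h(Y)$. Let $f_0$ be constant and let $\delta_0 = 2$. Choose finite-valued functions $\alpha_1,\alpha_2,\ldots$ that separate the points of $Y$, each refining the one before.

    Given $\psi_{k-1}$, $f_{k-1}$ and $\delta_{k-1}$, put
    \[
        C_k = C(\psi_{k-1}), \qquad \delta_k = \min\left\{ \frac{\delta_{k-1}}{2}, \frac{2^{-k}}{1 + C_k} \right\}.
    \]
    Apply Proposition~\ref{prop:step} with $\alpha_k$ and $\delta_k$ to get $\psi_k$ and $f_k$. Since $\nu(f_{k+1} \neq f_k) \leq 3\delta_k$, the $f_k$ converge almost surely to a function $f$ with $\nu(f \neq f_k) \leq 6\delta_k$.

    Each $\psi_k$ is a solution and $\Prob(\psi_k \neq f) \leq 7\delta_k$. So $\nu(f^*|_S \notin \mathcal{R}) \leq 7|S|\delta_k$ for every $k$. This probability is therefore zero, and by invariance $f$ is a solution.

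    Under $\lambda_f$ we have $f(y) = f(y')$, and hence $\lambda_f(f_k(y) \neq f_k(y')) \leq 12\delta_k$. By \eqref{eq:separation},
    \[
        \lambda_f\big( \alpha_k(y) \neq \alpha_k(y') \big) \leq (12 C_k + 1)\delta_k \to 0.
    \]
    These events increase to $\{y \neq y'\}$, which is therefore null. So $f^*$ is one-to-one on a set of full measure.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:threshold}]
    By Theorem~\ref{thm:embed}, every free ergodic system with entropy less than the supremum embeds in $X$. Conversely, suppose that all free ergodic systems of entropy less than $t$ embed, and let $0 < t' < t$. An iid field of entropy $t'$ is free and ergodic. Its image in $X$ is a factor of iid measure of entropy $t'$. So the supremum is at least $t$.
\end{proof}

\subsection{A mixing example}
\label{sec:example}
The example is an affine version of Ledrappier's three-dot system \cite{Led}.

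\begin{proof}[Proof of Proposition~\ref{prop:example}]
    Let $A = \mathbb{F}_3$ and
    \[
        X = \{ x \in A^{\Z^2} \colon x(v) + x(v+e_1) + x(v+e_2) = 1 \text{ for all } v \}.
    \]
    It contains the configuration $x(v) = v_1 \bmod 3$. So it is a coset of the compact group $X_0$ defined by the same equation with right side $0$. Let $\mu$ be the unique probability measure on $X$ that is invariant under adding elements of $X_0$. By uniqueness, $\mu$ is shift invariant.

    The characters of $A^{\Z^2}$ are indexed by the Laurent polynomials $q \in \mathbb{F}_3[u_1^{\pm 1},u_2^{\pm 1}]$, and the shift by $v$ multiplies $q$ by the monomial $u^v$. Let $I$ be the ideal generated by $1 + u_1 + u_2$. A character is constant on $X$ if $q \in I$, and it has mean zero under $\mu$ otherwise. The quotient by $I$ is the domain $\mathbb{F}_3[u_1^{\pm 1},(1+u_1)^{-1}]$, in which the monomials $u^v$ are distinct. So for $q \notin I$ and any $q'$, we have $u^v q - q' \in I$ for at most one $v$. Thus the covariance of a character with the shift of another vanishes for all but at most one shift. Since the characters span a dense subspace of $L^2(\mu)$, the measure $\mu$ is mixing.

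    A pattern of $X$ on $[0,m)^2$ is determined by the symbols on the row $[0,2m) \times \{0\}$. So every invariant measure on $X$ has zero entropy. An iid field has completely positive entropy \cite{OW}, so a factor of iid measure on $X$ would be a point mass at a constant configuration. There is no constant configuration in $X$, since $3a = 0$ in $\mathbb{F}_3$. Hence $X \notin \FIID(\Z^2)$, and by \eqref{eq:inclusion}, $X \notin \MEAS(\Z^2)$.
\end{proof}

\end{document}
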